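\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Fa}{F^{\rm app}}

\begin{document}
\title[Ghost effect with large temperature variations]{The ghost effect limit of the Boltzmann equation with large temperature variations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
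We derive the time-dependent ghost effect system from the hard sphere Boltzmann equation on the three-dimensional torus, with no restriction on the size of the temperature variation or of its gradient. The limit holds as long as the limit system has a smooth solution. The initial distribution may be arbitrarily far from local equilibrium, provided its five hydrodynamic moments are adjusted by an amount of the order of the Knudsen number. If the limit flow relaxes exponentially to rest, the Boltzmann solution is global and the limit is uniform in time. The proof adapts the method of weakly inhomogeneous data of Arkeryd--Esposito--Pulvirenti and Guo--Liu.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{The problem}
Consider a gas of hard spheres whose Knudsen and Mach numbers are both of order $\ve$. On the time scale of heat conduction, its distribution function $F(t,x,v)\geq0$ obeys
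\begin{equation}\label{be}
\ve\pa_tF+v\cdot\na F=\frac1\ve Q(F,F),\qquad F(0)=F_0,\qquad x\in\T^3,\ v\in\R^3.
\end{equation}
Here $\na=\na_x$, and the collision operator is written in the symmetric form
\begin{gather*}
Q(f,g)=Q^+(f,g)-\tfrac12\{f\nu(g)+g\nu(f)\},\qquad \nu(f)=\int_{\R^3}|v-v_*|f(v_*)\,dv_*,\\
Q^+(f,g)=\int_{\R^3\times\mathbb S^2}|v-v_*|f(v_*')g(v')\,d\omega dv_*,\qquad
v',\,v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\omega,
\end{gather*}
with $d\omega$ the uniform probability measure. We have $\int\psi Q(f,g)dv=0$ for $\psi=(1,v,|v|^2)$.

If the temperature varies by $O(\ve)$, the limit $\ve\to0$ gives the incompressible Navier--Stokes--Fourier system. If it varies by $O(1)$, formal expansions \cite{KGF,DEL,Bo,SATSB,BLUY} predict a different system. A flow of speed $O(\ve)$, partly driven by a thermal stress that is absent from the Navier--Stokes equations, changes the temperature at leading order although the flow itself vanishes in the limit. Sone calls this the \emph{ghost effect} \cite{So}. The problem studied here is to justify this prediction when the temperature variation is large.

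\subsection{The limit system and the initial layer}
We normalize the pressure to one. Given $T(t,x)>0$, set
\[
\theta=\log T,\qquad\rho=\frac1T,\qquad M=\frac{\rho}{(2\pi T)^{3/2}}e^{-\frac{|v|^2}{2T}},\qquad \eta=\frac{|v|^2}{2T}-\frac52,
\]
so that $\pa_\theta M=\eta M$. Let $L=-2Q(M,\cdot)$. Let $Pf$ be the element of ${\rm span}\{\psi M\}$ with the same $\psi$-moments as $f$, and $f^\perp=f-Pf$. The traceless part of a symmetric matrix is denoted by $(\cdot)_0$, and
\[
B=(v\otimes v)_0,\quad \D u=(\na u+\na u^{\top})_0,\quad \widehat A=(L+P)^{-1}(v\eta M),\quad\widehat B=(L+P)^{-1}(BM).
\]
By scaling, the heat conductivity and the viscosity are
\[
\kappa=\frac13\int\eta\,v\cdot\widehat A\,dv=\kappa_0\sqrt T,\qquad\mu=\frac1{10T}\int B:\widehat B\,dv=\mu_0\sqrt T,\qquad\kappa_0,\mu_0>0.
\]
Put $g=-\widehat A\cdot\na\theta$. By scaling and isotropy there are absolute constants $\Gamma_1,\Gamma_2$ such that
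\begin{equation}\label{stress}
\Sigma:=\int\widehat B\,\{Q(g,g)-v\cdot\na g\}\frac{dv}M=\Gamma_1T(\na^2T)_0+\Gamma_2(\na T\otimes\na T)_0 .
\end{equation}
With $\Gamma=\Gamma_1-\Gamma_2$, the \emph{ghost effect system} is
\begin{equation}\label{ghost}
\left\{\begin{aligned}
&\rho T=1,\qquad\pa_t\rho+\dv(\rho u)=0,\qquad5\dv u=2\dv(\kappa\na T),\\
&\pa_t(\rho u)+\dv(\rho u\otimes u)+\na\pi=\dv(\mu\D u)+\Gamma\,\Delta T\,\na T.
\end{aligned}\right.
\end{equation}
We take a smooth solution of \eqref{ghost} as given. For local well-posedness with large data, in the whole space, see \cite{LST1}. The associated first order correction to $M$ is
\begin{equation}\label{H1}
H_1=\frac{u\cdot v}TM-\widehat A\cdot\na\theta .
\end{equation}

Let $\lv=(1+|v|^2)^{1/2}$, and let $L^2_k$ be the space with norm $|f|_k=\|\lv^kf\|_{L^2_v}$. The leading part of the initial datum is any function $G_0(x,v)$ such that
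\begin{equation}\label{G0}
G_0\geq0,\qquad G_0\in C^\infty(\T^3;L^2_k)\ \text{ for all }k,\qquad\int\psi G_0\,dv=\big(\rho(0,x),0,3\big).
\end{equation}
Thus $G_0$ has the moments of $M_0=M|_{t=0}$, but it need not be close to $M_0$. We let $G(\tau,x,v)$ solve the spatially homogeneous equation, with $x$ as a parameter:
\begin{equation}\label{hbe}
\pa_\tau G=Q(G,G),\qquad G(0)=G_0 .
\end{equation}

\subsection{Main results}
Write $H^s_k=H^s(\T^3;L^2_k)$, with norm $\|\cdot\|_{s,k}$. On a time interval, put
\[
X^s=C_tH^s_k\cap L^2_tH^s_{k+1/2},\qquad Y^s=L^2_tH^s_{k-1/2}.
\]

\begin{theorem}\label{mth}
Let $(T,u,\pi)$ be a $C^\infty$ solution of \eqref{ghost} on $[0,t_*]\times\T^3$ with $T>0$, and assume \eqref{G0}. There are $R_0>0$ and functions
\[
q_j(x,v)=\mathbf 1_{|v|\leq R_0}\,\xi_j(x)\cdot\psi(v),\qquad\xi_j\in C^\infty(\T^3;\R^5),\quad j\geq1,
\]
with the following property. For all integers $s\geq2$, $k\geq10$ there exist $m\in\mathbb N$ and $\ve_0,\lambda,C>0$ such that, if $0<\ve\leq\ve_0$, $F_0\geq0$ and
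\begin{equation}\label{data}
\Big\|F_0-G_0\Big(1+\sum_{j=1}^m\ve^jq_j\Big)\Big\|_{s,k}\leq\ve^m,
\end{equation}
then \eqref{be} has a unique solution $F\in X^s$ on $[0,t_*]$. It is nonnegative, and
\begin{equation}\label{est}
\big\|F(t)-M(t)-\ve H_1(t)-\{G(t/\ve^2)-M_0\}\big\|_{s,k}\leq C\big(\ve^2+\ve e^{-\lambda t/\ve^2}\big).
\end{equation}
In particular, for each $t>0$, $\int(1,\ve^{-1}v,|v|^2)F\,dv=(\rho,\rho u,3)+O(\ve)$ in $H^s$.
\end{theorem}

For the second result, let $\|f\|_{E^s}=\int\lv^3\|f(\cdot,v)\|_{H^s}dv$, and let $s_0\geq2$ be the integer of Proposition \ref{small} below.

\begin{theorem}\label{gth}
Suppose that the solution of \eqref{ghost} is global and that, for some constant $T_\infty>0$ and every $l$,
\begin{equation}\label{relax}
\|T(t)-T_\infty\|_{C^l}+\|u(t)\|_{C^l}\leq C_le^{-\lambda_lt},\qquad\lambda_l>0 .
\end{equation}
Let $s\geq s_0$ and $k\geq10$. Then $m$ and $\ve_0$ can be chosen so that every $F_0\geq0$ satisfying \eqref{data} gives a global solution $F\geq0$ of \eqref{be}. It converges exponentially in $E^s$ to the global Maxwellian with the same mass, momentum and energy. Moreover, \eqref{est} holds for all $t\geq0$ in the norm of $E^s$.
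\end{theorem}

Hypothesis \eqref{relax} allows arbitrarily large temperature ratios. Indeed, for any smooth positive $T(0,x_1)$, a solution of \eqref{ghost} is obtained from
\[
\pa_t\rho=-\tfrac45\kappa_0\,\pa_1^2\rho^{-1/2},\qquad u=\tfrac25\kappa\na T,
\]
the momentum equation serving to define $\pi$. This scalar equation is uniformly parabolic by the maximum principle, so \eqref{relax} holds. Even in this example $G_0$ may depend on all three space variables, subject only to \eqref{G0}.

The datum $G_0(1+\sum\ve^jq_j)$ is nonnegative for small $\ve$, so \eqref{data} can always be met. The factors $q_j$ prepare the hydrodynamic moments so that the initial layer emits no sound. Data that launch sound waves of amplitude $\ve$, and domains with boundary, are not treated here.

We turn to earlier work. The diffusive limit near a constant state is well understood, both for strong solutions \cite{DEL,BU,Guo,BMM} and for renormalized ones \cite{GSR}. See \cite{BK} for a recent low Mach number limit at high Reynolds number. In these works the temperature fluctuation tends to zero with $\ve$. Caflisch \cite{Ca} allows local Maxwellians of large amplitude, but only on the Euler time scale, that is, for $t=O(\ve)$ in \eqref{be}. Lachowicz \cite{La} adds the initial layer of Grad \cite{Gr}, for data close to a local Maxwellian. At the level of fluid equations, low Mach number limits with large temperature variations were obtained by Alazard \cite{Al} and by Levermore, Sun and Trivisa \cite{LST2}.

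The closest results for the Boltzmann equation itself are the following. Huang, Wang, Wang and Yang \cite{HWWY} justify the limit around a one-dimensional diffusion wave. Esposito, Guo, Marra and Wu \cite{EGMW} prove the ghost effect for the stationary problem in a bounded domain with diffuse reflection. In both papers the temperature variation is independent of $\ve$ but small. We know of no earlier derivation of \eqref{ghost} in three dimensions with a large temperature variation, even for well-prepared data.

Our strategy is that of Arkeryd, Esposito and Pulvirenti \cite{AEP}, in the form given by Guo and Liu \cite{GL}. It has three steps.

Step 1. At the scale of the mean free path, a smooth datum is weakly inhomogeneous. The solution therefore follows \eqref{hbe} at each point, until $G$ has relaxed to $M_0$.

Step 2. We prove a stability estimate near $M$ with polynomial velocity weights. As in \cite{Ca,AEP,GL}, the perturbation is split into a damped part with polynomial tails and a Gaussian part, each with its own equation.

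Step 3. We join the two regimes at a time $t\sim\ve^2|\log\ve|$. For Theorem \ref{gth} we pass, at a time $t\sim|\log\ve|$, to the theory near a global Maxwellian.

The main difficulty is in Step 2. The energy identity for the Gaussian part contains the term $\ve^{-1}\int\sigma\,\beta\cdot\na\theta$, where $\beta$ and $\sigma$ are its velocity and entropy fluctuations. Gronwall's inequality then gives only $e^{Ct/\ve}$. We add a third component to the splitting. It is a temperature fluctuation solving a heat equation whose source is chosen to cancel this term. The resulting estimate loses only a fixed power of $\ve$, which an expansion of high order can pay for. Measuring the temperature on a different scale from the velocity and the pressure, and correcting the velocity by the heat flux, are ideas from the fluid theory \cite{Al}.

Section \ref{pre} contains estimates for the collision operator. Sections \ref{outer} and \ref{layer} construct the Hilbert expansion and the initial layer. Section \ref{stab} proves the stability estimate, and Section \ref{proof} proves the theorems.

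{\it Notations:} The constants $c,C,\lambda>0$ do not depend on $\ve\in(0,1)$. We write $(\cdot,\cdot)_k$ for the inner product of $L^2_k$, $\|\cdot\|_k=\|\cdot\|_{0,k}$, and $\|f\|_{L^1_1}=\int\lv|f|dv$. The Gaussian norms are
\[
|f|_M^2=\int\frac{f^2}M\,dv,\qquad\langle f,h\rangle=\iint\frac TMfh\,dvdx,\qquad\|f\|_M^2=\langle f,f\rangle .
\]
For functions of $x$ alone, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\T^3)$. The letter $\iota$ denotes a multi-index.

\section{Preliminary}\label{pre}
We begin with two results from the literature. The first combines \cite{MW}, \cite{Gu,MV} and \cite[Theorem 1.2]{Mo}.

\begin{proposition}\label{hom}
Let $f_0\geq0$ be nonzero and belong to every $L^2_k$. Then $\pa_\tau f=Q(f,f)$, $f(0)=f_0$, has a unique global solution $f\geq0$ conserving mass, momentum and energy. It is bounded in every $L^2_k$ on bounded time intervals. Its $L^1$ distance to the Maxwellian with the same moments is at most $Ce^{-\lambda\tau}$. The constants are uniform when $|f_0|_0$ is bounded and the parameters of that Maxwellian stay in a compact set.
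\end{proposition}

The second is \cite[Theorem 2.2]{BMM}, and is used only for Theorem \ref{gth}.

\begin{proposition}\label{small}
There is $s_0$ such that for each integer $s\geq s_0$ there are $\delta_0,\ve_0,\lambda,C>0$ with the following property. Let $\ve\leq\ve_0$. Let $F_0\geq0$ have the same total mass, momentum and energy as a global Maxwellian $\mathcal M$, and suppose $\|F_0-\mathcal M\|_{E^s}\leq\delta_0\ve$. Then \eqref{be} has a unique global solution $F\geq0$ in $E^s$, and
\[
\|F(t)-\mathcal M\|_{E^s}\leq Ce^{-\lambda t}\|F_0-\mathcal M\|_{E^s}.
\]
\end{proposition}

In \cite{BMM} the Maxwellian is the standard one. By Galilean invariance and scaling, the constants are uniform for $\mathcal M$ in a compact family.

The next lemma is a Young type inequality in the spirit of \cite{Gu,ACG}. We prove it because its leading constant matters.

\begin{lemma}\label{gain}
For $k\geq9$,
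\begin{equation}\label{Qplus}
\begin{split}
|Q^+(f,h)|_{k-1/2}\leq{}&\frac2k\big(\|f\|_{L^1}|h|_{k+1/2}+\|h\|_{L^1}|f|_{k+1/2}\big)\\
&+C_k\big(\|f\|_{L^1_1}|h|_{k-1/2}+\|h\|_{L^1_1}|f|_{k-1/2}\big).
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Put $n=k-1/2$. By duality we must bound
\[
\iiint|v-v_*|\langle v'\rangle^n|f(v_*)h(v)\phi(v')|\,d\omega dvdv_*,\qquad\|\phi\|_{L^2}=1 .
\]
By symmetry it suffices to treat $|v_*|\leq|v|$. Let $z=|v'-v_*|/|v-v_*|$. Under $d\omega$, the variable $z$ has law $2z\,dz$ on $[0,1]$. For fixed $z$ and $v_*$, polar coordinates centered at $v_*$ show that the integral of $\phi(v')^2$ in $v$, averaged over the azimuth of $\omega$, equals $z^{-3}$. Since $\langle v'\rangle\leq z\lv+2\langle v_*\rangle$,
\[
|v-v_*|\langle v'\rangle^n\leq z^n\lv^{n+1}+C_k\lv^n\langle v_*\rangle .
\]
Apply the Cauchy--Schwarz inequality for fixed $z$ and $v_*$. The claim follows from $\int_0^12z^{n-1/2}dz=2/k$ and $\int_0^12z^{-1/2}dz=4$.
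\end{proof}

In particular,
\begin{equation}\label{bil}
|Q(f,h)|_{k-1/2}\leq C\big(\|f\|_{L^1_1}|h|_{k+1/2}+\|h\|_{L^1_1}|f|_{k+1/2}\big).
\end{equation}
Fix $c_0>0$, and call $b(v)$ \emph{admissible} if $\int b\,dv\geq c_0$ and $\|b\|_{L^1}\leq2\int b\,dv$. We have $\nu(b)\geq\lv\int b\,dv-2\|b\|_{L^1_1}$ and $8/k<1$. Hence \eqref{Qplus} gives, for admissible $b$,
\begin{equation}\label{coer}
\begin{split}
2(Q^+(|b|,|h|),|h|)_k+(|\nu(h)b|,|h|)_k&-(\nu(b)h,h)_k\\
&\leq-c|h|^2_{k+1/2}+C(1+|b|^2_{k+1/2})|h|_k^2 .
\end{split}
\end{equation}
The left side dominates $2(Q(b,h),h)_k$. So, given a bound on $|b|_{k+1/2}$, there are $K>0$ and $\chi=\mathbf 1_{|v|\leq R}$ such that
\begin{equation}\label{coer2}
2(Q(b,h),h)_k-K|\chi h|_k^2\leq-c|h|^2_{k+1/2}.
\end{equation}
For a background $b(t,x,v)$ we write
\[
\cT_b=\pa_t+\ve^{-1}v\cdot\na-2\ve^{-2}Q(b,\cdot).
\]

\begin{lemma}\label{crude}
Let $b(t,x,\cdot)$ be admissible, with $|b|_{k+1/2}\leq C_b$, on $[t_0,t_1]\times\T^3$. For $h_0\in H^0_k$ and $S\in Y^0$, the problem $\cT_bh=S$, $h(t_0)=h_0$, has a unique solution in $X^0$, and
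\begin{equation}\label{crude1}
\|h\|_{X^0}\leq Ce^{C_0(t_1-t_0)/\ve^2}\big(\|h_0\|_k+\|S\|_{Y^0}\big).
\end{equation}
For the operator $\cT_b+\ve^{-2}K\chi$ one has instead
\begin{equation}\label{crude2}
\sup_t\|h\|_k+\ve^{-1}\|h\|_{L^2_tH^0_{k+1/2}}\leq C\big(\|h_0\|_k+\|S\|_{Y^0}\big).
\end{equation}
The constants depend only on $k,c_0,C_b$. The same holds for functions independent of $x$.
\end{lemma}
\begin{proof}
The energy identity in $H^0_k$ holds whenever $h\in X^0$ and $(\pa_t+\ve^{-1}v\cdot\na)h\in Y^0$, as one sees by mollifying in $x$ and truncating in $v$. The estimates then follow from \eqref{coer} and \eqref{coer2}. They remain true, uniformly in $\vartheta\in[0,1]$, when $2Q(b,h)$ is replaced by $2\vartheta Q(b,h)-(1-\vartheta)\lv h$. For $\vartheta=0$ the equation is solved along characteristics. The method of continuity gives existence for $\vartheta=1$.
\end{proof}

We recall the classical properties of $L$ \cite[Chapter 7]{CIP}. They are uniform for Maxwellians in a compact family. The operator $L$ is self-adjoint in $L^2(M^{-1}dv)$, $P$ is the orthogonal projection onto its kernel, and
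\begin{equation}\label{gap}
\int\frac{fLf}M\,dv\geq c\,|\lv^{1/2}f^\perp|_M^2 .
\end{equation}
Moreover $\nu(M)\sim\lv$, and $L-\nu(M)$ is bounded for each norm $|\lv^l\cdot|_M$, $l\geq0$. By induction on $l$, $(L+P)^{-1}$ is bounded for these norms too. Finally,
\begin{equation}\label{Gbil}
|\lv^{l-1/2}Q(f,h)|_M\leq C|\lv^{l+1/2}f|_M\,|\lv^{l+1/2}h|_M,\qquad l\geq0 .
\end{equation}
This follows from the Cauchy--Schwarz inequality, the identity $M'M_*'=MM_*$ and the bound $\lv\leq\langle v'\rangle\langle v_*'\rangle$.

The following lemma transfers the spectral gap to polynomial weights. The auxiliary norm is the device of \cite{GMM}.

\begin{lemma}\label{poly}
Let $k\geq10$. Then $L+P:L^2_{k+1/2}\to L^2_{k-1/2}$ is an isomorphism. There is a Hilbert norm $[\cdot]$, equivalent to $|\cdot|_k$, such that solutions of $\pa_\tau f+(L+P)f=S$ satisfy
\begin{equation}\label{lyap}
\frac d{d\tau}[f]^2+c|f|^2_{k+1/2}\leq C|S|^2_{k-1/2}.
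\end{equation}
All constants are uniform for Maxwellians in a compact family.
\end{lemma}
\begin{proof}
Let $k\geq9$ first. By \eqref{coer}, $\mathcal L=L+P+K\chi$ is coercive on $L^2_{k+1/2}$ for large $K$ and $R$. Write $e^{-\tau(L+P)}f=f_1+f_2$, where
\[
\pa_\tau f_1+\mathcal Lf_1=0,\quad f_1(0)=f;\qquad\pa_\tau f_2+(L+P)f_2=K\chi f_1,\quad f_2(0)=0 .
\]
Then $|f_1|_k$ decays exponentially, and so does $|f_2|_M$ by \eqref{gap}. Thus the semigroup decays exponentially in $L^2_k$, and $L+P$ is injective. For surjectivity, take $f_1=\mathcal L^{-1}S$ by the Lax--Milgram theorem and add the Gaussian function $(L+P)^{-1}K\chi f_1$.

For $k\geq10$ set
\[
[f]^2=\delta|f|_k^2+\int_0^\infty|e^{-\tau(L+P)}f|^2_{k-1/2}\,d\tau .
\]
Its derivative along a solution is at most
\[
-c\delta|f|^2_{k+1/2}+C\delta|f|_k^2-|f|^2_{k-1/2}+C|S|_{k-1/2}|f|_{k+1/2}.
\]
Since $|f|_k^2\leq|f|_{k+1/2}|f|_{k-1/2}$, a small $\delta$ gives \eqref{lyap}.
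\end{proof}

Let $\cG$ be the class of functions $f(t,x,v)$ that are smooth in $(t,x)$ with values in every $L^2_k$ and satisfy
\[
\sup_{t,x}|\lv^l\pa^\iota_{t,x}f|_M<\infty\qquad\text{for all }l,\iota .
\]
It contains $M$. It is stable under $\pa_{t,x}$, multiplication by $v$, $P$ and $Q$. It is also stable under $(L+P)^{-1}$. Indeed, Lemma \ref{poly} gives smoothness in $L^2_k$. The Gaussian bounds follow by induction on $|\iota|$, after differentiating $(L+P)f=S$ and using \eqref{Gbil} and injectivity.

\section{The Hilbert expansion}\label{outer}
A formal series $\sum\ve^jH_j$ with $H_0=M$ solves \eqref{be} if, with $H_{-1}=0$,
\begin{equation}\label{hier}
LH_j=Z_j:=\sum_{i=1}^{j-1}Q(H_i,H_{j-i})-v\cdot\na H_{j-1}-\pa_tH_{j-2},\qquad j\geq1 .
\end{equation}

\begin{proposition}\label{hilb}
There are $H_j\in\cG$ solving \eqref{hier}, with $H_1$ given by \eqref{H1} and $H_j(-v)=(-1)^jH_j(v)$. Under \eqref{relax}, the seminorms of $H_1$ and $H_2$ in $\cG$ are bounded for $t\geq0$, and those of every $H_j$ grow at most polynomially in $t$.
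\end{proposition}

We shall use the Gaussian integrals
\begin{equation}\label{mom}
\begin{gathered}
\int\psi\,\eta M\,dv=(-\rho,0,0),\qquad\int\eta^2M\,dv=\tfrac52\rho,\qquad\int v_1^2M\,dv=1,\\
\int v_1^2\eta M\,dv=0,\qquad\int v_1^2\eta^2M\,dv=\tfrac52,\qquad\int v_1^2|v|^2M\,dv=5T .
\end{gathered}
\end{equation}
The first lemma describes the kinetic response to a temperature fluctuation $\zeta$ at constant pressure. It will be used again in Section \ref{stab}.

\begin{lemma}\label{corr}
There are $\Theta\in\cG^3$ and $\Theta_0\in\cG$, odd in $v$, with $\Theta$ equivariant under rotations, such that $\Phi_1\zeta=\Theta\cdot\na\zeta+\Theta_0\zeta$ satisfies
\begin{gather}
L\Phi_1\zeta=-v\cdot\na(\zeta\eta M)+2Q(H_1,\zeta\eta M),\label{c1}\\
\int v|v|^2\Phi_1\zeta\,dv=0,\qquad\int v\,\Phi_1\zeta\,dv=\tfrac25\kappa\na\zeta+a\zeta,\label{c2}\\
P\{\pa_t(\zeta\eta M)+v\cdot\na\Phi_1\zeta\}=(\pa_t\zeta+\cA\zeta)\eta M .\label{c3}
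\end{gather}
Here $a(t,x)$ is a smooth vector field, and $\cA\zeta=-T\dv(\frac25\kappa\na\zeta+a\zeta)-\zeta\pa_t\theta$ is uniformly elliptic. The coefficients $\Theta_0$ and $a$ are linear in $(u,\na\theta)$.
\end{lemma}
\begin{proof}
By \eqref{mom} and parity, the right side of \eqref{c1} has zero $\psi$-moments. Apply $(L+P)^{-1}$ to it. Then add the unique term $(W\cdot v/T)M$ that makes the first integral in \eqref{c2} vanish. Since $\int v_i|v|^2\widehat A_jdv=2T\kappa\delta_{ij}$, this gives $\Theta=-\widehat A+\frac25\kappa vM$ and the second identity in \eqref{c2}.

The braces in \eqref{c3} have zero momentum by parity, and zero energy by \eqref{mom} and \eqref{c2}. Their mass is
\[
-\pa_t(\rho\zeta)+\dv\big(\tfrac25\kappa\na\zeta+a\zeta\big)=-\rho(\pa_t\zeta+\cA\zeta).
\]
These are the moments of the right side of \eqref{c3}.
\end{proof}

\begin{lemma}\label{linghost}
Let $\mathcal B_1,\mathcal B_2$ be differential operators in $x$ of orders at most one and two, with smooth coefficients. Let $f_1,f_2,f_3$ be smooth, with $\int f_1dx=0$. Then the system
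\begin{equation}\label{lg}
\left\{\begin{aligned}
&\dv w=f_1,\qquad\pa_t\varphi+\cA\varphi+w\cdot\na\theta=f_2,\\
&\rho\pa_tw-\dv(\mu\D w)+\na\varpi=\mathcal B_1w+\mathcal B_2\varphi+f_3
\end{aligned}\right.
\end{equation}
has a smooth solution $(\varphi,w,\varpi)$ on $[0,t_*]\times\T^3$.
\end{lemma}
\begin{proof}
Subtracting $\na\Delta^{-1}f_1$ from $w$, we may assume $f_1=0$. Take zero initial data and use Fourier--Galerkin approximations, divergence free for $w$. Test the last equation with $\pa^{2\iota}\pa_tw$. Induction on $l$ gives
\[
\|\pa_tw\|_{H^l}\leq C\big(\|w\|_{H^{l+2}}+\|\varphi\|_{H^{l+2}}+\|f_3\|_{H^l}\big).
\]
Next test it with $\pa^{2\iota}w$ for $|\iota|\leq l$, and test the equation for $\varphi$ with $\pa^{2\iota}\varphi$ for $|\iota|\leq l+1$. The preceding bound controls $[\pa^\iota,\rho]\pa_tw$, and $\|\D w\|^2\geq2\|\na w\|^2$. The coupling terms are bounded by $C\|\varphi\|_{H^{l+2}}\|w\|_{H^l}$. Hence
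\[
e_l=\sum_{|\iota|\leq l}\|\sqrt\rho\,\pa^\iota w\|^2+\|\varphi\|^2_{H^{l+1}}
\]
satisfies
\begin{equation}\label{el}
e_l'+c\big(\|\na w\|^2_{H^l}+\|\na\varphi\|^2_{H^{l+1}}\big)\leq Ce_l+C\|(f_2,f_3)\|_{H^{l+1}}\sqrt{e_l}.
\end{equation}
We may therefore pass to the limit. The pressure solves an elliptic equation with operator $\dv(T\na\,\cdot)$, and smoothness in $t$ follows from the equations.
\end{proof}

\begin{proof}[The proof of Proposition \ref{hilb}]
Equation \eqref{hier} is solvable exactly when
\begin{equation}\label{solv}
\pa_t\int\psi H_{j-2}\,dv+\dv\int v\otimes\psi\,H_{j-1}\,dv=0,
\end{equation}
and then it determines $H_j^\perp\in\cG$. By parity, \eqref{solv} consists of the mass and energy equations for even $j$, and of the momentum equation for odd $j$. For $n\geq1$ write $PH_{2n}=(p_n+\varphi_n\eta)M$. By \eqref{mom} and the self-adjointness of $L$, condition \eqref{solv} for $j=2n+1$ reads
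\begin{equation}\label{mome}
\pa_t\int vH_{2n-1}\,dv+\na p_n+\dv\Pi_n=0,\qquad\Pi_n=\int\widehat B\,Z_{2n}\frac{dv}M .
\end{equation}
By isotropy, radial terms in $Z_{2n}$ do not contribute to $\Pi_n$.

\emph{Step 1. The first orders.} Since $v\cdot\na M=(v\cdot\na\theta)\eta M$, the function \eqref{H1} solves \eqref{hier} for $j=1$. For $j=2$, condition \eqref{solv} is the first line of \eqref{ghost}.

To compute $\Pi_1$, put $\pa_u=-u\cdot\na_v$, so that $H_1=\pa_uM+g$. Translate the identities $Q(M,M)=0$ and $2Q(M,g)=v\cdot\na M$ in $v$, and differentiate with respect to the translation. This is legitimate because $(L+P)^{-1}$ depends smoothly on the Maxwellian. We obtain
\[
Q(\pa_uM,\pa_uM)=\tfrac12L\pa_u^2M,\qquad2Q(\pa_uM,g)=L\pa_ug+\pa_u(v\cdot\na M).
\]
The second identity and Lemma \ref{poly} show that $\pa_ug\in\cG$. It follows that
\[
Z_2=L\big(\tfrac12\pa_u^2M+\pa_ug\big)-\frac{v\otimes v:\na u}TM-(\pa_t+u\cdot\na)M+Q(g,g)-v\cdot\na g .
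\]
As $g$ has zero momentum, $\int B\pa_ug\,dv=0$. Therefore
\[
\Pi_1=\rho(u\otimes u)_0-\mu\D u+\Sigma .
\]
Modulo gradients, $\dv(T\na^2T)=-\Delta T\na T$ and $\dv(\na T\otimes\na T)=\Delta T\na T$. So, by \eqref{stress} and \eqref{ghost}, equation \eqref{mome} holds for $n=1$ with a smooth $p_1$. We normalize $\int p_1dx=0$.

\emph{Step 2. The induction.} Let $n\geq1$. Suppose that $H_0,\dots,H_{2n-1}$, $H_{2n}^\perp$ and $p_n$ are known, that $\int p_ndx=0$, and that \eqref{solv} holds for $j\leq2n+1$. These conditions do not involve $\varphi=\varphi_n$. By \eqref{c1}, the general solution of \eqref{hier} for $j=2n,2n+1$ is
\[
H_{2n}=\varphi\eta M+\text{known},\qquad H_{2n+1}=\Phi_1\varphi+\frac{w\cdot v}TM+\text{known},
\]
with $\varphi$ and $w$ arbitrary. By \eqref{c2} and \eqref{c3}, the energy and mass equations for $j=2n+2$ are the first line of \eqref{lg}. Here $f_1$ is the sum of $-\frac35\pa_tp_n$ and a divergence, so its mean is zero.

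It remains to impose \eqref{mome} with $n+1$ in place of $n$. In $Z_{2n+2}$ the term $\pa_t(\varphi\eta M)$ is radial. So is $Q(\varphi\eta M,\varphi\eta M)$, which occurs when $n=1$ and is the only term quadratic in the unknowns. The highest derivatives come from $-v\cdot\na H_{2n+1}$. By isotropy,
\[
\Pi_{n+1}=-\mu\D w+d(T)(\na^2\varphi)_0+\text{terms linear in }(w,\varphi,\na\varphi)+\text{known},
\]
with $d$ smooth. Up to terms of order at most two in $\varphi$,
\[
\dv\{d(\na^2\varphi)_0\}=\tfrac23\na(d\Delta\varphi).
\]
Similarly, by \eqref{c2}, $\pa_t\int v\Phi_1\varphi\,dv$ equals $\frac25\na(\kappa\pa_t\varphi)$ plus terms linear in $\varphi$, $\na\varphi$ and $\pa_t\varphi$. In the latter terms we substitute $\pa_t\varphi$ from the first line of \eqref{lg}. After the gradients are absorbed into the pressure, we reach the second line of \eqref{lg}. Lemma \ref{linghost} now gives $\varphi$, $w$ and $p_{n+1}$. We normalize $\int p_{n+1}dx=0$, which completes the induction.

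\emph{Step 3. Large times.} Assume \eqref{relax}. By \eqref{ghost} and elliptic regularity, all space-time derivatives of $T-T_\infty$, $u$ and $\na\pi$ decay exponentially. So do the seminorms of $H_1$, $H_2^\perp$ and $p_1$. Each coefficient of $\mathcal B_1$, of $\mathcal B_2$ and of the lower order part of $\cA$ contains one of these decaying factors. Note that $PH_2$ does not enter these coefficients, because $Q(PH_2,\varphi\eta M)$ is radial.

Consequently the term $Ce_l$ in \eqref{el} may be replaced by $Ce^{-\lambda t}e_l$, and
\[
\sqrt{e_l(t)}\leq C\int_0^t\|(f_2,f_3)\|_{H^{l+1}}\,dt' .
\]
For $n=1$ the sources decay exponentially, so $H_2$ is bounded. For larger $n$, polynomial growth follows by induction.
\end{proof}

\section{The initial layer for data far from equilibrium}\label{layer}
In this section $\tau=t/\ve^2$, and $L,P$ are associated with $M_0$. Let $\cI$ be the class of functions $f(\tau,x,v)$, continuous in $\tau\geq0$ and smooth in $x$ with values in every $L^2_k$, such that
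\[
\sup_x|\pa_x^\iota f(\tau)|_k\leq Ce^{-\lambda\tau}
\]
for all $k$ and $\iota$, with $C,\lambda>0$ depending on $k,\iota$.

\begin{proposition}\label{app}
There are $I_j\in\cI$, $j\geq0$, and functions $q_j$ of the form stated in Theorem \ref{mth}, such that $I_0=G-M_0$ and the following holds. For $N\geq2$ put
\[
H=\sum_{j=0}^N\ve^jH_j(t),\qquad I=\sum_{j=0}^N\ve^jI_j(t/\ve^2),\qquad\Fa=H+I .
\]
Then $\Fa(0)=G_0(1+\sum_{j=1}^N\ve^jq_j)$, and
\[
\mathcal E=\pa_t\Fa+\ve^{-1}v\cdot\na\Fa-\ve^{-2}Q(\Fa,\Fa)
\]
satisfies $\|\mathcal E(t)\|_{s,k}\leq C\ve^{N-1}$ for all $s,k$. Under \eqref{relax}, the constant grows at most polynomially in $t$.
\end{proposition}

\begin{lemma}\label{laylem}
We have $G-M_0\in\cI$. Moreover, let $S\in\cI$, let $f_0\in C^\infty(\T^3;L^2_k)$ for all $k$, and assume
\begin{equation}\label{momcond}
\int\psi f_0\,dv+\int_0^\infty\!\!\int\psi S\,dvd\tau=0\qquad\text{for all }x .
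\end{equation}
Then the solution of $\pa_\tau f-2Q(G,f)=S$, $f(0)=f_0$, belongs to $\cI$.
\end{lemma}
\begin{proof}
By \eqref{Qplus} and the conservation laws, $\frac d{d\tau}|G|_k^2\leq C|G|_k^2$, uniformly in $x$. The difference $G(\cdot,x)-G(\cdot,y)$ solves the linear problem of Lemma \ref{crude}, with $\ve=1$, no transport, and background $\frac12(G(\cdot,x)+G(\cdot,y))$. Hence $G$ depends continuously on $x$ on bounded time intervals. The same lemma shows that the linearization of \eqref{hbe} at $G$ is invertible. By \eqref{bil} and the implicit function theorem, $G$ is smooth in $x$. So is $f$.

The function $I_0=G-M_0$ has zero moments, and therefore
\[
\pa_\tau I_0+(L+P)I_0=Q(I_0,I_0).
\]
By Proposition \ref{hom} and the conservation of energy, $\|I_0\|_{L^1_1}\to0$ uniformly in $x$. By \eqref{bil}, the right side of \eqref{lyap} is then absorbed by the left side for large $\tau$. Thus $\sup_x|I_0|_k$ decays exponentially for every $k$.

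For $f$, condition \eqref{momcond} gives $\int\psi f(\tau)dv=-\int_\tau^\infty\!\int\psi S\,dvd\tau'$, so $Pf$ decays exponentially. Write
\[
\pa_\tau f+(L+P)f=2Q(I_0,f)+Pf+S .
\]
For large $\tau$ the first term on the right is absorbed in \eqref{lyap}. On bounded intervals we use Lemma \ref{crude}. Hence $\sup_x|f|_k$ decays exponentially for every $k$. This argument used no derivatives of $S$ or $f_0$.

The function $\pa_x^\iota I_0$ has zero moments and solves an equation of the same form as $f$. Its source is a sum of collision terms, each containing a lower derivative of $I_0$. Induction on $|\iota|$ gives $I_0\in\cI$. Differentiating the equation for $f$ and \eqref{momcond}, the same induction gives $f\in\cI$.
\end{proof}

\begin{proof}[The proof of Proposition \ref{app}]
The coefficient of $\ve^j$ in the Taylor expansion of $\sum_i\ve^iH_i(\ve^2\tau)$ is
\[
\widetilde H_j(\tau)=\sum_{2l\leq j}\frac{\tau^l}{l!}\pa_t^lH_{j-2l}(0),\qquad\widetilde H_0=M_0 .
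\]
For $j\geq1$ we solve successively $\pa_\tau I_j-2Q(G,I_j)=S_j$, where
\[
S_j=-v\cdot\na I_{j-1}+2\sum_{i=1}^jQ(\widetilde H_i,I_{j-i})+\sum_{i=1}^{j-1}Q(I_i,I_{j-i})\in\cI,
\]
with the initial condition $I_j(0)=G_0q_j-H_j(0)$.

Choose $R_0$ so that $G_0(x,\cdot)$ has positive mass in $\{|v|\leq R_0\}$ for every $x$. Then the matrix $\int_{|v|\leq R_0}\psi\otimes\psi\,G_0dv$ is smooth and positive definite. So there is a unique smooth $\xi_j$ for which \eqref{momcond} holds, and Lemma \ref{laylem} gives $I_j\in\cI$.

Finally,
\begin{align*}
\ve^2\mathcal E={}&\{\ve^2\pa_tH+\ve v\cdot\na H-Q(H,H)\}\\
&+\{\pa_\tau I+\ve v\cdot\na I-2Q(H,I)-Q(I,I)\}.
\end{align*}
The first braces are $O(\ve^{N+1})$ by \eqref{hier}. In the second, replace $H$ by $\sum_{j\leq N}\ve^j\widetilde H_j$. The error is $O(\ve^{N+1})$, because $I$ decays exponentially in $\tau$. After this replacement all terms of order at most $N$ cancel by construction.
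\end{proof}

\section{Linear stability with large temperature variations}\label{stab}
Write $H=M+\ve H_1+\ve^2H'$ and
\[
\cT=\cT_H=\pa_t+\ve^{-1}v\cdot\na+\ve^{-2}L-2\ve^{-1}Q(H_1+\ve H',\cdot).
\]
In this section, constants depend only on $k$, on the range of $T$, on bounds for finitely many derivatives of $\theta$ and $u$, and on a bound for $\sup_{t,x}|\lv H'|_M$. They do not depend on the length of the time interval.

\begin{proposition}\label{lin}
Let $k\geq10$. There are $C,\Lambda>0$ such that, for small $\ve$ and $0\leq t_0<t_*\leq\ve^{-1/2}$, the solution of $\cT h=S$, $h(t_0)=h_0$, on $[t_0,t_*]$ satisfies
\[
\|h\|_{X^0}\leq C\ve^{-2}e^{\Lambda t_*}\big(\|h_0\|_k+\|S\|_{Y^0}\big).
\]
\end{proposition}

The proof splits $h$ into three parts: $h_1$ with polynomial tails, $r$ with Gaussian tails, and a temperature mode
\[
\Phi\zeta=\ve^{-1}\zeta\eta M+\Phi_1\zeta .
\]
By \eqref{c1}, the terms of order $\ve^{-2}$ in $\cT\Phi\zeta$ cancel. By \eqref{c3},
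\begin{equation}\label{TPhi}
\cT\Phi\zeta=\ve^{-1}(\pa_t\zeta+\cA\zeta)\eta M+\ve^{-1}R_1+R_2,
\end{equation}
where
\begin{align*}
R_1&=\{\zeta\pa_t(\eta M)+v\cdot\na\Phi_1\zeta\}^\perp-2Q(H_1,\Phi_1\zeta)-2Q(H',\zeta\eta M),\\
R_2&=\pa_t\Phi_1\zeta-2Q(H',\Phi_1\zeta).
\end{align*}
Thus, by \eqref{Gbil},
\begin{equation}\label{R12}
PR_1=0,\qquad\|R_1\|_M\leq C\|\zeta\|_{H^2},\qquad\|R_2\|_M\leq C\big(\|\pa_t\zeta\|_{H^1}+\|\zeta\|_{H^1}\big).
\end{equation}

For the Gaussian part we write
\[
Pr=\Big(\alpha+\frac{\beta\cdot v}T+\gamma\eta\Big)M,\qquad\sigma=\tfrac52\gamma-\alpha=T\int\eta r\,dv .
\]
The functions $\alpha$, $\beta$ and $\sigma$ are its pressure, velocity and entropy fluctuations.

Let $J=(1-\ve^2\Delta)^{-1}$ and $\|f\|_*=\|J^{1/2}f\|$. This norm is dual to $(\|f\|^2+\ve^2\|\na f\|^2)^{1/2}$. Multiplication by a Lipschitz function is therefore bounded for it, uniformly in $\ve$. By Plancherel's identity,
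\begin{equation}\label{J}
\|\na f\|_*\leq\ve^{-1}\|f\|,\qquad\|\na Jf\|\leq\|\na f\|_*,\qquad\ve^{-1}\|(1-J)f\|\leq\|\na f\|_* .
\end{equation}

The weight $T/M$ satisfies
\[
(\ve\pa_t+v\cdot\na)\log\frac TM=\Omega:=(1-\eta)(v\cdot\na\theta+\ve\pa_t\theta),\qquad|\Omega|\leq C\lv^3 .
\]
To compensate this cubic growth we introduce the damping
\[
\dd(v)=K_1\ve^{-1}\lv^3\,\mathbf 1_{\lv>\delta\ve^{-1/2}},
\]
with $\delta$ small and $K_1$ large, both independent of $\ve$. The system for $(r,\zeta)$ is
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\pa_t\zeta+\cA\zeta=-J(\beta\cdot\na\theta),\\
&\cT r+\dd r=\ve^{-1}J(\beta\cdot\na\theta)\,\eta M-\ve^{-1}R_1-R_2+S_g,\\
&\zeta(t_0)=0,\qquad r(t_0)=0 .
\end{aligned}\right.
\end{equation}
By \eqref{TPhi}, it implies
\begin{equation}\label{sum}
\cT(r+\Phi\zeta)=S_g-\dd r .
\end{equation}

\begin{lemma}\label{key}
Let $\|S_g\|_M\in L^2_t$. For small $\ve$, the system \eqref{sys} has a solution, and
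\begin{equation}\label{keyest}
\|r(t)\|_M^2+\|\zeta(t)\|^2_{H^2}\leq Ce^{Ct}\int_{t_0}^t\|S_g\|_M^2\,dt' .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1. Existence for fixed $\ve$.} The function $(T/M)^{1/2}r$ solves a transport equation with damping coefficient
\[
\ve^{-2}\nu(M)+\dd-\frac\Omega{2\ve}\geq c\,(\ve^{-2}\lv+\dd),
\]
by the choice of $\delta$ and $K_1$. The operator $L-\nu(M)$ is a bounded perturbation. By \eqref{Gbil}, the operator $\ve^{-1}Q(H_1+\ve H',\cdot)$ is of size $O(\ve)$ relative to the damping. Because of $J$, the map $r\mapsto\zeta$ is bounded from $L^2_t$ into $L^2_tH^3\cap H^1_tH^1$. So $R_1$ and $R_2$ depend boundedly on $r$ in $L^2_t$. Picard iteration on short intervals of fixed length yields a solution, with $\|r\|_M$ bounded and $\|(\lv+\dd)^{1/2}r\|_M\in L^2_t$. This justifies the computations below.

\emph{Step 2. The temperature mode.} By \eqref{J} and the product rule,
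\[
\|J(\beta\cdot\na\theta)\|_{H^1}+\ve^{-1}\|(1-J)(\beta\cdot\na\theta)\|\leq C\big(\|\na\beta\|_*+\|r\|_M\big).
\]
Testing the first equation of \eqref{sys} with $(1-\Delta)^2\zeta$ gives
\begin{equation}\label{E1}
\frac d{dt}\|\zeta\|^2_{H^2}+c\|\zeta\|^2_{H^3}\leq C\big(\|\na\beta\|_*^2+\|r\|_M^2+\|\zeta\|^2_{H^2}\big).
\end{equation}
The same equation and \eqref{R12} give
\begin{equation}\label{R2}
\|R_2\|_M\leq C\big(\|\zeta\|_{H^3}+\|\na\beta\|_*+\|r\|_M\big).
\end{equation}

\emph{Step 3. The energy estimate.} Pair the second equation with $r$. Since $\langle f\eta M,r\rangle=(f,\sigma)$ for $f=f(x)$, and since $R_1$ and the collision terms have zero moments,
\begin{equation}\label{id}
\begin{split}
\frac12\frac d{dt}\|r\|_M^2&+\ve^{-2}\langle Lr,r\rangle+\langle\dd r,r\rangle
=\frac1{2\ve}\langle\Omega r,r\rangle+\frac1\ve\big(J(\beta\cdot\na\theta),\sigma\big)\\
&+\frac1\ve\big\langle2Q(H_1+\ve H',r)-R_1,r^\perp\big\rangle+\langle S_g-R_2,r\rangle .
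\end{split}
\end{equation}
By parity and \eqref{mom},
\[
\int\frac TM(1-\eta)(v\cdot\na\theta)(Pr)^2dv=2(\beta\cdot\na\theta)\int v_1^2(1-\eta)(\alpha+\gamma\eta)M\,dv=-2\sigma\,\beta\cdot\na\theta .
\]
The factor $T$ in the weight is what makes exactly $\sigma$ appear here. The two singular terms in \eqref{id} now combine:
\begin{align*}
\frac1{2\ve}\langle\Omega Pr,Pr\rangle+\frac1\ve\big(J(\beta\cdot\na\theta),\sigma\big)
&=-\frac1\ve\big((1-J)(\beta\cdot\na\theta),\sigma\big)+O(\|r\|_M^2)\\
&\leq C\|r\|_M\big(\|\na\beta\|_*+\|r\|_M\big).
\end{align*}

Put $\mathcal D=\ve^{-1}\|\lv^{1/2}r^\perp\|_M$. By \eqref{gap}, $\ve^{-2}\langle Lr,r\rangle\geq c\mathcal D^2$. The cross term $\ve^{-1}\langle\Omega Pr,r^\perp\rangle$ is at most $C\|r\|_M\mathcal D$.

In $\frac1{2\ve}\langle\Omega r^\perp,r^\perp\rangle$, the region $\lv\leq\delta\ve^{-1/2}$ contributes at most $C\delta^2\mathcal D^2$. On the complement we use $|r^\perp|^2\leq2r^2+2(Pr)^2$. The first part is at most $\langle\dd r,r\rangle$ for large $K_1$. The second is at most $C\|r\|_M^2$, because $Pr$ has Gaussian tails.

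By \eqref{Gbil} and \eqref{R12}, the term of \eqref{id} containing $Q$ and $R_1$ is at most
\[
C\big(\|r\|_M+\ve\mathcal D+\|\zeta\|_{H^2}\big)\mathcal D .
\]
For small $\delta$ and $\ve$, these bounds and \eqref{R2} yield
\begin{equation}\label{E2}
\begin{split}
\frac d{dt}\|r\|_M^2+c\mathcal D^2\leq{}&C\big(\|r\|_M^2+\|\zeta\|^2_{H^2}+\|S_g\|_M^2\big)\\
&+C\|r\|_M\big(\|\na\beta\|_*+\|\zeta\|_{H^3}\big).
\end{split}
\end{equation}

\emph{Step 4. Viscous dissipation.} It remains to control $\|\na\beta\|_*$. We use moment equations, following the compensation method of \cite{Ka,Guo}. Put
\[
\mathcal N=\mathcal D+\|r\|_M+\|\zeta\|_{H^2}+\ve\|\zeta\|_{H^3}+\|S_g\|_M .
\]
By \eqref{sys},
\begin{align*}
\ve\pa_tr+v\cdot\na r={}&-\ve^{-1}Lr^\perp+2Q(H_1+\ve H',r)-\ve\dd r\\
&+J(\beta\cdot\na\theta)\eta M-R_1-\ve R_2+\ve S_g .
\end{align*}
Every polynomial moment of the right side is bounded in $L^2_x$ by $C\mathcal N$. For $\ve R_2$ this follows from \eqref{R2} and $\ve\|\na\beta\|_*\leq\|\beta\|$.

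Let $\Pi=\int Br\,dv=\int Br^\perp dv$. Integrate against $B$, $v$ and $|v|^2/3$, and use $\rho T=1$:
\[
\ve\pa_t\Pi+\D\beta=z_1,\qquad\ve\pa_t(\rho\beta)+\na\alpha=z_2,\qquad\ve\pa_t\alpha+\tfrac53\dv\beta=z_3 .
\]
Each $z_i$ is a moment of the right side above minus the divergence of a moment of $r^\perp$. By \eqref{J},
\[
\|z_i\|_*+\|\na\Pi\|_*\leq C\mathcal N .
\]
Also $\ve\pa_t\beta=T(z_2-\na\alpha)+\ve\beta\pa_t\theta$, so $\|\ve\pa_t\beta\|_*\leq C(\mathcal N+\|\na\alpha\|_*)$. Since $\|\D\beta\|_*^2\geq2\|\na\beta\|_*^2$, integration by parts gives
\begin{align*}
\ve\frac d{dt}(J\Pi,\D\beta)&\leq-2\|\na\beta\|_*^2+C\mathcal N\big(\|\na\beta\|_*+\|\na\alpha\|_*+\mathcal N\big),\\
\ve\frac d{dt}(J(\rho\beta),\na\alpha)&\leq-\|\na\alpha\|_*^2+C\mathcal N\|\na\alpha\|_*+C\big(\|\na\beta\|_*+\mathcal N\big)^2 .
\end{align*}
Let $\mathcal J=\ve(J\Pi,\D\beta)+\delta_1\ve(J(\rho\beta),\na\alpha)$, with $\delta_1$ small. Then $|\mathcal J|\leq C\|r\|_M^2$, and
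\begin{equation}\label{E3}
\frac{d\mathcal J}{dt}+\|\na\beta\|_*^2\leq C\mathcal N^2 .
\end{equation}

\emph{Step 5. Conclusion.} Set
\[
\mathcal W=\|r\|_M^2+\delta_2\mathcal J+\delta_3\|\zeta\|^2_{H^2}.
\]
First choose $\delta_2$ so small that $\delta_2|\mathcal J|\leq\frac12\|r\|_M^2$ and that the term $C\delta_2\mathcal D^2$ from \eqref{E3} is absorbed by \eqref{E2}. Next choose $\delta_3\ll\delta_2$, so that the term $C\delta_3\|\na\beta\|_*^2$ from \eqref{E1} is absorbed by \eqref{E3}. For small $\ve$, the term $C\delta_2\ve^2\|\zeta\|^2_{H^3}$ is absorbed by \eqref{E1}. Young's inequality handles the last line of \eqref{E2}. We arrive at
\[
\mathcal W'\leq C\mathcal W+C\|S_g\|_M^2,\qquad\mathcal W(t_0)=0,
\]
and \eqref{keyest} follows.
\end{proof}

\begin{proof}[The proof of Proposition \ref{lin}]
For small $\ve$ the background $H$ is admissible. Put $n_0=\|h_0\|_k+\|S\|_{Y^0}$, and solve
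\[
(\cT+\ve^{-2}K\chi)h_1=S,\qquad h_1(t_0)=h_0 .
\]
The function $S_g=\ve^{-2}K\chi h_1$ has bounded support in $v$. By \eqref{crude2},
\[
\|h_1\|_{X^0}\leq Cn_0,\qquad\int_{t_0}^{t_*}\|S_g\|_M^2dt\leq C\ve^{-2}n_0^2 .
\]
Take $(r,\zeta)$ from Lemma \ref{key}, and let $\tilde h=h_1+r+\Phi\zeta$. By \eqref{sum} and \eqref{keyest},
\[
\cT\tilde h=S-\dd r,\qquad\tilde h(t_0)=h_0,\qquad\|\tilde h\|_{X^0}\leq C\ve^{-2}e^{\Lambda t_*}n_0 .
\]
On the support of $\dd$ we have $M\leq Ce^{-c/\ve}e^{-c|v|^2}$. Since $t_*\leq\ve^{-1/2}$, it follows that
\[
\|\dd r\|_{Y^0}\leq Ce^{-c/\ve}e^{\Lambda t_*}n_0\leq\tfrac12n_0
\]
for small $\ve$. Repeat the construction with zero initial datum and source $\dd r$, and sum the resulting geometric series. This gives an exact solution with the stated bound. It is the only one, by Lemma \ref{crude}.
\end{proof}

\section{The proofs of Theorems \ref{mth} and \ref{gth}}\label{proof}
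Fix $s$ and $k$. We treat the two theorems together, on an interval $[0,t_*]$ with $t_*\leq\Lambda_*|\log\ve|$. For Theorem \ref{mth}, $t_*$ is given and $\Lambda_*=1$. For Theorem \ref{gth} we take $t_*=\Lambda_*|\log\ve|$. Here $\Lambda_*$ is chosen, using \eqref{relax}, so that for small $\ve$
\begin{equation}\label{tstar}
\|M(t)-M_\infty\|_{s,k}+\|H_1(t)\|_{s,k}\leq\ve^2\qquad\text{for }t\geq t_*,
\end{equation}
where $M_\infty$ is the value of $M$ at $T=T_\infty$.

By Proposition \ref{hilb}, any fixed seminorm of $H'$ on $[0,t_*]$ exceeds that of $H_2$ by at most one when $\ve\leq\ve_0(N)$. So the constant $\Lambda$ in Proposition \ref{lin} does not depend on $N$.

\begin{lemma}\label{full}
There is an integer $m_1$, independent of $N$, such that for $\ve\leq\ve_0(N)$ the solution of $\cT_{\Fa}h=S$, $h(0)=h_0$, on $[0,t_*]$ satisfies
\begin{equation}\label{fullest}
\|h\|_{X^s}\leq\ve^{-m_1}\big(\|h_0\|_{s,k}+\|S\|_{Y^s}\big).
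\end{equation}
\end{lemma}
\begin{proof}
Fix an integer $l\geq3+\Lambda\Lambda_*$. Then the factor $C\ve^{-2}e^{\Lambda t_*}$ in Proposition \ref{lin} is at most $\ve^{-l}$. Since $I_0,\dots,I_{l+2}\in\cI$, there is $\Lambda_1$, independent of $N$, such that
\[
\sup_x|I|_{k+1/2}\leq C_N\ve^{l+3}\qquad\text{for }t\geq t_\ve:=\Lambda_1\ve^2|\log\ve| .
\]

On $[0,t_\ve]$ we have $\Fa=G(t/\ve^2)+o(1)$ in $L^\infty_xL^2_{k+1/2}$. As $G\geq0$, the background is admissible, with bounds independent of $N$. So \eqref{crude1} costs a factor $C\ve^{-C_0\Lambda_1}$ on this interval.

On $[t_\ve,t_*]$ we have $\Fa=M+o(1)$, which is again admissible, and $\cT h=S+2\ve^{-2}Q(I,h)$. By \eqref{bil},
\[
\ve^{-l}\|2\ve^{-2}Q(I,h)\|_{Y^0}\leq C_N\ve\|h\|_{X^0}.
\]
This term is therefore absorbed in Proposition \ref{lin}. Combining the two intervals proves \eqref{fullest} for $s=0$, with an exponent independent of $N$.

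The function $\pa_x^\iota h$ solves the same equation. Its source is $\pa_x^\iota S$ plus multiples of
\[
\ve^{-2}Q(\pa_x^{\iota'}\Fa,\pa_x^{\iota-\iota'}h),\qquad0\neq\iota'\leq\iota .
\]
By \eqref{bil}, these terms are bounded in $Y^0$ by $C\ve^{-2}\|h\|_{X^{|\iota|-1}}$. Induction on $|\iota|$, justified by difference quotients, completes the proof.
\end{proof}

\begin{proof}[The proof of Theorem \ref{mth}]
Take $N=m=2m_1+6$. Then $F=\Fa+h$ solves \eqref{be} exactly when
\[
\cT_{\Fa}h=\ve^{-2}Q(h,h)-\mathcal E,\qquad h(0)=F_0-\Fa(0).
\]
By \eqref{data} and Proposition \ref{app}, $\|h(0)\|_{s,k}+\|\mathcal E\|_{Y^s}\leq\ve^{2m_1+4}$ for small $\ve$. Since $s\geq2$, \eqref{bil} and the Sobolev inequalities give
\[
\|Q(f,h)\|_{Y^s}\leq C\|f\|_{X^s}\|h\|_{X^s}.
\]
By \eqref{fullest}, the associated map sends the ball of radius $\ve^{m_1+3}$ in $X^s$ into the ball of radius $C\ve^{m_1+4}$. Its Lipschitz constant there is $C\ve$. Hence it has a fixed point. Now \eqref{est} follows from
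\[
F-M-\ve H_1-I_0=\ve^2H'+\ve I_1+\sum_{j=2}^N\ve^jI_j+h .
\]
The statement about the moments follows from \eqref{est}, since $I_0$ has zero moments.

If $F+f\in X^s$ is another solution, then $\cT_{\Fa}f=\ve^{-2}Q(2h+f,f)$ and $f(0)=0$. The norm $y(t)$ of $f$ in $X^s$ on $[0,t]$ is continuous, vanishes at $t=0$, and satisfies $y\leq C\ve y+C\ve^{-m_1-2}y^2$. Thus $y\equiv0$.

It remains to prove that $F\geq0$. We saw in Lemma \ref{full} that $\Fa$ is $o(1)$-close in $L^\infty_xL^1_v$ to a nonnegative function with density bounded below. The same is true of $F$, so $F$ is admissible. Its negative part satisfies
\[
\pa_tF_-+\ve^{-1}v\cdot\na F_-\leq\ve^{-2}\{2Q^+(|F|,F_-)-\nu(F)F_-\}.
\]
By \eqref{coer},
\[
\frac d{dt}\|F_-\|_k^2\leq C\ve^{-2}\big(1+\|F\|^2_{s,k+1/2}\big)\|F_-\|_k^2 .
\]
The coefficient is integrable in time and $F_-(0)=0$. Hence $F_-=0$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{gth}]
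The preceding proof gives $F\geq0$ and \eqref{est} on $[0,t_*]$, where $t_*=\Lambda_*|\log\ve|$. The constant in \eqref{est} is independent of $\ve$, because $H_2$ is bounded. By \eqref{tstar} and the embedding $H^s_k\subset E^s$,
\[
\|F(t_*)-M_\infty\|_{E^s}\leq C\ve^2 .
\]
Let $\mathcal M$ be the global Maxwellian with the conserved mass, momentum and energy of $F$. Then $\|\mathcal M-M_\infty\|_{E^s}\leq C\ve^2$, and so
\[
\|F(t_*)-\mathcal M\|_{E^s}\leq C\ve^2\leq\delta_0\ve .
\]
Proposition \ref{small} continues $F$ to all $t\geq t_*$, with
\[
\|F(t)-\mathcal M\|_{E^s}\leq C\ve^2e^{-\lambda(t-t_*)}.
\]
Together with \eqref{tstar} and the decay of $I_0$, this gives \eqref{est} in $E^s$ for $t\geq t_*$.
\end{proof}

\end{document}
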